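\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Pure point Floquet spectrum for bounded potentials]{Pure point Floquet spectrum for the quantum rotor driven by an arbitrary bounded potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Schr\"odinger equation on the circle with a real, bounded, time-periodic potential has pure point Floquet spectrum for almost every driving frequency, and for almost every value of the dispersion parameter. No smoothness and no smallness are assumed.
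\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

This paper concerns the stability of a periodically driven quantum rotor. Let $\T=\R/2\pi\Z$, let $V\in L^\infty(\T^2)$ be real-valued, and consider
\begin{equation}\label{eq}
iu_t=-ku_{xx}+k^\nu V(x,t)u,\qquad x\in\T,\quad t\in\R,
\end{equation}
where $k>0$ is a parameter. We treat two cases at once:\smallskip

\noindent{\bf (A)} $\nu=0$, where $k$ is the dispersion parameter;

\noindent{\bf (B)} $\nu=1$, where a change of time turns \eqref{eq} into $iu_t=-u_{xx}+V(x,\omega t)u$ with frequency $\omega=1/k$.\smallskip

The system is called stable if the orbit of every solution is precompact in $L^2(\T)$. This holds exactly when the propagator over one period, $U(k)$, has pure point spectrum \cite{EV}. We work with the Floquet operator
\[
K(k)=-i\partial_t+kD^2+k^\nu V,\qquad D=-i\partial_x,
\]
on $\cH=L^2(\T^2)$. The operator $e^{-2\pi iK(k)}$ is unitarily equivalent to $1\otimes U(k)$ (see \cite{H0,Y}), and an eigenfunction $\phi$ with eigenvalue $E$ gives the solution $e^{-iEt}\phi(x,t)$. In the basis $e^{i(pt+nx)}$, the free part of $K(k)$ is multiplication by $p+kn^2$. Let $\Lambda_k$ be multiplication by $\la p+kn^2\ra$, where $\la s\ra=(1+|s|^2)^{1/2}$. Elementary perturbation theory gives the following.

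\begin{lemma}\label{elem}
If $\int_\T V(x,t)\,dx=0$ for a.e.\ $t$, then $\Lambda_k^{-1}V\Lambda_k^{-1}$ is Hilbert--Schmidt.
\end{lemma}
\begin{proof}
After summation in $p$, the square of its Hilbert--Schmidt norm is at most
\[
C\sum_{l,\,d\ne0}|\widehat V(l,d)|^2\sum_n\la l+kd(2n+d)\ra^{-2}\le C_k\|V\|_2^2.\qedhere
\]
\end{proof}

\begin{corollary}
If $k$ is rational, then $K(k)$ has pure point spectrum.
\end{corollary}
Indeed, the mean of $V$ in $x$ is removed by a time-dependent phase and a shift of the energy. By Weyl's theorem the essential spectrum is then discrete, so the spectrum is countable. For irrational $k$ the numbers $p+kn^2$ are dense in $\R$, and this argument gives nothing. The problem is to decide whether stability holds for typical $k$.

Bellissard \cite{Be} obtained pure point spectrum for small analytic potentials and a large set of parameters by the KAM method. That method was extended to finitely differentiable potentials in \cite{DS,DLSV} and to tori of higher dimension in \cite{EK}, again for small coupling. For potentials of arbitrary size, Howland \cite{H} showed that there is no absolutely continuous spectrum if $V$ is smooth enough in time (see also \cite{N,J}). He obtained pure point spectrum after adding an independent random variable to each unperturbed level. All the results on pure point spectrum at irrational $k$ that we know from the literature require some regularity of $V$. We show that boundedness is enough, and that one parameter suffices.

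\begin{theorem}\label{main}
Let $V\in L^\infty(\T^2)$ be real-valued and let $\nu\in\{0,1\}$. For Lebesgue almost every $k>0$, the operator $K(k)$ has pure point spectrum, and so \eqref{eq} is stable. Moreover, it has an orthonormal basis of eigenfunctions that belong to $L^2_tH^s_x$ for all $s<1/2$.
\end{theorem}

\noindent{\bf Remark.} The exceptional set cannot be removed. In Section~\ref{s5} we show that, for each irrational $k$, a Baire generic continuous potential has no eigenvalues at all.\smallskip

\noindent{\bf Remark.} Several ideas in the proof come from earlier work. Averaging the first-order (``one-collision'') term in $k$, which turns restriction to parabolas into Plancherel's identity, is taken from Denisov \cite[Lemma 2.1]{D2}; for generic parameters in evolution equations see also \cite{D1}. Spectral averaging and weak-type bounds for resolvents are standard in localization theory \cite{SW,AM}. The use of one parameter to remove resonances between a slowly and a rapidly moving part of the system is in the spirit of \cite{BG}. In our setting, eigenfunctions can only be expected to decay like a small power, and the coupling between neighboring dyadic blocks of modes is critical for the estimates we use. We deal with this by proving weak-type bounds with respect to the spectral measure itself.\smallskip

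Section~\ref{s2} contains the one-collision estimate and the statement of the main averaging bound, which is proved in Section~\ref{s3}. In Section~\ref{s4} we run an induction on scales and prove Theorem~\ref{main}. Section~\ref{s5} treats exceptional parameters, and the Appendix lists standard facts about dissipative operators.\medskip

{\bf Some notation:}\smallskip

$\bullet$ Measures on $\T$ and $\T^2$ are normalized, and $\widehat V(l,d)$ is the coefficient of $e^{i(lt+dx)}$. The symbol $\|\cdot\|$ denotes the norm in $\cH$ or the operator norm.

$\bullet$ In Sections \ref{s2}--\ref{s4} and in the Appendix we assume $V\ge0$, since adding a constant only shifts the spectrum. We fix an interval $I=[2^j,2^{j+1})$ with $j\in\Z$, a basis vector $f=e^{i(p_0t+n_0x)}$, and $\sigma\in[\frac13,\frac12)$. Constants in $\lesssim$ and $\sim$ may depend on $V,I,f,\sigma$.

$\bullet$ $N$ and $M$ are powers of two, not smaller than a fixed $N_*\ge 2+|n_0|+|I|^{-1/2}$. The projections onto the modes $|n|\le N$, $|n|>N$ and $N<|n|\le2N$ are $P_N$, $Q_N$ and $S_N$.

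$\bullet$ We write $\zeta=k-iy$ with $y\ge0$, and $z=E+iw$ with $w>0$. Then $K(\zeta)=K(k)-iyW$, where $W=D^2+\nu V\ge D^2$. Put $G(\zeta,z)=(K(\zeta)-z)^{-1}$, and let $G_N(\zeta,z)$ be the resolvent of $Q_NK(\zeta)Q_N$ on $Q_N\cH$.

$\bullet$ $\mu_k$ is the spectral measure of $f$ for $K(k)$, and $d\m=d\mu_k(E)\,dk$ on $I\times\R$. We have $\int E^2d\mu_k\lesssim1$ for $k\in I$.

$\bullet$ $\cP_y(s)=\pi^{-1}y/(s^2+y^2)$ and $\rho(\zeta,z)=\pi^{-1}\Im\la G(\zeta,z)f,f\ra$.

$\bullet$ For $\psi$ in the domain of $K(k)$, we put $[\psi]_N=\|\la D\ra^\sigma\Lambda_k^{2/3}P_N\psi\|$.

\section{The one-collision estimate and the main averaging bound.}\label{s2}

Fix $N$ and drop it from $P_N,Q_N,S_N$. Divide $I$ into intervals $J$ of length $N^{-2}$ with centers $k_J$. For each $J$, define
\[
\zeta_J=k_J-iN^{-2},\qquad R=(-i\partial_t+\zeta_JD^2)^{-1}Q,\qquad
B=QV\Lambda_{k_J}^{-2/3}(N/\la D\ra)^\sigma P .
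\]
Notice that $\|N^{-2}D^2R\|\le1$. If $k\in J$, then $\Lambda_k\sim\Lambda_{k_J}$ on the modes $|n|\le 2N$. Hence
\begin{equation}\label{v}
QVP\psi=Bv,\qquad v=(\la D\ra/N)^\sigma\Lambda_{k_J}^{2/3}P\psi,\qquad \|v\|\sim N^{-\sigma}[\psi]_N .
\end{equation}

\begin{lemma}\label{onecol}
There are numbers $\eps_N>0$ such that $\sum_N\eps_N^2<\infty$ and
\[
\sum_J|J|\Bigl(N\|N^{-1}DRB\|_\HS^2+\|\Lambda_{k_J}^{-1/3}SB\|_\HS^2\Bigr)\lesssim\eps_N^2 .
\]
\end{lemma}
\begin{proof}
The moduli of all matrix elements change by bounded factors when $k_J$ is replaced by any $k\in J$. So we can replace the sum over $J$ by an integral over $I$.

Consider a transition from the mode $n$ to the mode $m=n+d$, where $|n|\le N<|m|$. Put $\Delta=m^2-n^2$ and $\gamma=m^2/N^2$. Then $\gamma\ge1$ and $\gamma/\Delta\lesssim N^{-1}$. For the first operator, the sum in $p$ is
\[
\sum_p\frac{\gamma\la p+kn^2\ra^{-4/3}}{(p+l+km^2)^2+\gamma^2}\lesssim\Phi(l+k\Delta),
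\qquad \Phi=\la\cdot\ra^{-4/3}*\cP_\gamma .
\]
We have $\int\Phi\lesssim1$ and $\int_{|s|>s_0}\Phi\lesssim(\gamma/s_0)^{1/3}$. Also, $|l+k\Delta|\gtrsim\Delta$ on $I$ unless $|l|\sim\Delta$. Therefore
\[
\sum_J|J|\,\|N^{-1}DRB\|_\HS^2\lesssim
\sum_{l,d}|\widehat V(l,d)|^2\sum_n\frac{(N/\la n\ra)^{2\sigma}}{\Delta}
\bigl(\chi_{|l|\sim\Delta}+N^{-1/3}\bigr).
\]
For fixed $d$, we estimate the sum of $(N/\la n\ra)^{2\sigma}/\Delta$ over $n$, using $2\sigma<1$.

(i) If $|d|>4N$ or $|n|\le N/2$, then $|d|>N/2$ and $\Delta\sim d^2$. These terms give $O(N/d^2)$.

(ii) If $|n|>N/2$ and $|d|\le N$, then $m$ and $n$ have the same sign. There are at most $|d|$ such $n$, and $\Delta\sim|d|N$. These terms give $O(1/N)$.

(iii) If $|n|>N/2$ and $N<|d|\le4N$, then $\Delta\sim N|2n+d|$. These terms give $O(N^{-1}\log N)$, and those among them with $\Delta\sim|l|$ give $O(1/N)$.

Thus the first operator satisfies the claim with
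\[
\eps_N^2=N^{-1/4}+\sum_{l,\,d\ne0}|\widehat V(l,d)|^2
\Bigl(\frac{N^2}{d^2}\chi_{|d|>N/2}+\chi_{|l|\sim|d|N}\Bigr).
\]
The sum of the last bracket over dyadic $N$ is bounded uniformly in $l$ and $d$, so $\sum\eps_N^2<\infty$.

For the second operator, the sum in $p$ is $O(\la l+k\Delta\ra^{-2/3})$. Its integral over $I$ is $O(\Delta^{-2/3})=O(N^{2/3}/\Delta)$, since $|m|\le2N$. By (i)--(iii), the total is $O(N^{-1/3}\log N)$.
\end{proof}

We now introduce one quantity that controls the resolvent on high modes. Consider the row operator
\[
Y=\bigl(N^{-1/2}S,\ N^{-1/2}QVS,\ N^{1/2}\eps_N^{-1}B\bigr):\cH^3\to Q\cH .
\]
Let $Z$ be the row formed by the six bounded operators $LRY$ and $LR^*Y$, where $L\in\{1,\,QVQ,\,N^{-2}D^2\}$. Put
\[
b_J=1+\|N^{-1}DRY\|_\HS^2+\eps_N^{-2}\|\Lambda_{k_J}^{-1/3}SB\|_\HS^2 .
\]
Since $\sum_p\gamma/((p+s)^2+\gamma^2)\lesssim1$ for $\gamma\ge1$, the first two entries of $Y$ contribute $O(1)$ to $b_J$. Using Lemma~\ref{onecol} and $\|ND^{-1}Q\|\le1$, we get
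\begin{equation}\label{b}
\sum_J|J|\,b_J\lesssim1,\qquad N^2\|D^{-1}Z\|_\HS^2\lesssim b_J .
\end{equation}
For $k\in J$, define
\[
X_N(\zeta,z)=b_J+\|Z^*G_N(\zeta,z)Z\| .
\]
By \eqref{opharnack} in the Appendix,
\begin{equation}\label{Xh}
X_N(\zeta,z')\le\Bigl(2+\frac{|z-z'|^2}{\Im z\,\Im z'}\Bigr)X_N(\zeta,z).
\end{equation}

\begin{lemma}\label{peel}
Let $k\in J$, $0\le y\le N^{-2}$ and $A\in\{S,SVQ\}$. Write $G_N=G_N(\zeta,z)$ and $X=\la z\ra^2X_N(\zeta,z)$. Then
\begin{gather}
w\|AG_N\|^2\lesssim NX,\qquad \|AG_NB\|\lesssim\eps_NX,\label{AG}\\
w\|G_NB\|^2+\|B^*(G_N-R)B\|\lesssim\eps_N^2X/N .\label{GB}
\end{gather}
\end{lemma}
\begin{proof}
Put $\Gamma=(\zeta_J-\zeta)D^2-\zeta^\nu QVQ+z$. The operators $\Gamma R$ and $R\Gamma$ are bounded, and the resolvent identity gives
\[
G_N-R=R\Gamma R+(R\Gamma)G_N(\Gamma R).
\]
We have $\|Y^*R\Gamma RY\|\lesssim\la z\ra b_J$. Both $\Gamma RY$ and $\Gamma^*R^*Y$ are linear combinations of the entries of $Z$ with coefficients $O(\la z\ra)$. Hence $\|Y^*(G_N-R)Y\|\lesssim X$.

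Since $\Im R=N^{-2}D^2R^*R$, we also get $\|\Im Y^*G_NY\|\lesssim X$. By \eqref{ward2}, this bounds $w\|G_NY\|^2$ and $w\|Y^*G_N\|^2$. It remains to read off the entries and to use $\|ARB\|\lesssim\eps_N(b_J/N)^{1/2}$.
\end{proof}

\begin{lemma}\label{shell}
Let $k\in I$, and let $z,z_1$ have moduli at most $3$ and imaginary parts $w,w_1>0$. If $Q_N(K(k)-z)\psi=0$, then
\begin{equation}\label{flux}
\|Q_N\psi\|\lesssim\Bigl(\frac{X_N(k,z)}{Nw}\Bigr)^{1/2}N^{-\sigma}[\psi]_N .
\end{equation}
Moreover, with $X=X_N(k,z_1)$ and a constant $C_0$,
\begin{equation}\label{rec}
[\psi]_{2N}\le(1+C_0\eps_NX)[\psi]_N+C_0|z-z_1|\Bigl(\frac{NX}{w_1}\Bigr)^{1/2}N^\sigma\|Q_N\psi\| .
\end{equation}
\end{lemma}
\begin{proof}
With $v$ from \eqref{v},
\begin{equation}\label{Qpsi}
Q\psi=G_N(k,z_1)\bigl(-k^\nu Bv+(z-z_1)Q\psi\bigr).
\end{equation}
Taking $z_1=z$ and using \eqref{GB}, we get \eqref{flux}. Next,
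$(-i\partial_t+kD^2)S\psi=zS\psi-k^\nu(SVQ\psi+SBv)$, so
\[
\|\Lambda_k^{2/3}S\psi\|\lesssim\|S\psi\|+\|SVQ\psi\|+\|\Lambda_{k_J}^{-1/3}SBv\| .
\]
The last term is at most $\eps_NX\|v\|$. The other two are estimated by \eqref{Qpsi} and \eqref{AG}. Since $[\psi]_{2N}\le[\psi]_N+CN^\sigma\|\Lambda_k^{2/3}S\psi\|$, we obtain \eqref{rec}.
\end{proof}

To use \eqref{rec}, we need bounds on $X_N$ at the energies that carry $\mu_k$. These energies depend on $k$ and may form a Lebesgue null set. The following result is our main estimate.

\begin{theorem}\label{avg}
Put $c=1/2000$. Suppose $1\le T\le N$ and $w+yN^2\ge1/T$. Then, for all $\lambda\ge1$,
\[
\m\{(k,E):X_N(k-iy,E+iw)>\lambda\}\lesssim\lambda^{-1}+(T/N)^c .
\]
\end{theorem}
It is proved in the next section.

\section{Averaging with respect to the spectral measure.}\label{s3}

The proof uses two facts. If the wave has little mass above the mode $M$, then $\rho$ hardly changes when it is averaged in $k$ on a scale $y\ll w/M^2$. On the other hand, this averaging smooths the resolvent $G_N$ in the energy on the scale $yN^2$. When $N\gg M$, that scale can be much larger than $w$.

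\subsection{Slow dependence of $\rho$ on $k$.}
Let $k\in I$ and $\psi=G(k,z)f$. We have $1=\la\psi,(K(k)-\bar z)f\ra\lesssim\la z\ra\|\psi\|$. So the equation for $\psi$ gives
\begin{equation}\label{triv}
M^{-\sigma}[\psi]_M\lesssim\|\Lambda_k\psi\|\lesssim\la z\ra\|\psi\| .
\end{equation}

\begin{lemma}\label{compare}
Let $w\le1$ and $0<y\le\min(w,M^{-2})$. Put
\[
\theta=\eps_M^2\,\frac{X_M(k,z)+X_M(k-iy,z)}{Mw},\qquad
\varkappa=\la z\ra^3\Bigl(M\sqrt{y/w}+\sqrt\theta+\theta\Bigr)\frac{[\psi]_M}{M^\sigma\|\psi\|}.
\]
Then $\rho(k-iy,z)\ge(1-C\varkappa)\rho(k,z)$.
\end{lemma}
\begin{proof}
We use the notation of Section~\ref{s2} with $N=M$ and omit $z$ from the resolvents. Put $\xi=P\psi$. Then $Q\psi=-k^\nu G_M(k)Bv$, and \eqref{GB} gives $\|Q\psi\|\lesssim\la z\ra\sqrt\theta\,\|v\|$.

Let $\psi'=\xi-\zeta^\nu G_M(\zeta)Bv$. A direct computation shows that $(K(\zeta)-z)\psi'=f-e_1-e_2-e_3$, where
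\begin{gather*}
e_1=iyPW\xi,\qquad e_2=(\zeta^{2\nu}-k^{2\nu})PVG_M(\zeta)Bv,\\
e_3=k^{2\nu}PV\bigl(G_M(\zeta)-G_M(k)\bigr)Bv .
\end{gather*}
Since $\|\la D\ra\xi\|\lesssim M\|v\|$ and $y\le w$, the bounds \eqref{ward3} and \eqref{GB} yield
\[
\|G(\zeta)e_1\|\lesssim M\sqrt{y/w}\,\|v\|,\qquad
\|G(\zeta)e_2\|\lesssim\la z\ra\sqrt\theta\,\|v\| .
\]
Next, $\Lambda_{k_J}^{-2/3}PVQ=(\la D\ra/M)^\sigma B^*$. The operator $R$ cancels in the difference of the resolvents, so \eqref{GB} gives $\|\Lambda_{k_J}^{-2/3}e_3\|\lesssim\la z\ra^2w\theta\|v\|$. The identity
\[
G(\zeta)(-i\partial_t+k_JD^2)P=P+G(\zeta)\bigl(z-\zeta^\nu V+(k_J-\zeta)D^2\bigr)P
\]
implies $\|G(\zeta)\Lambda_{k_J}P\|\lesssim\la z\ra/w$. Hence $\|G(\zeta)e_3\|\lesssim\la z\ra^3\theta\|v\|$.

As $\|\psi'\|\ge\|\xi\|\ge\|\psi\|-\|Q\psi\|$, we conclude that $\|G(\zeta)f\|\ge(1-C\varkappa)\|\psi\|$. Finally, \eqref{ward} gives $\pi\rho(\zeta,z)\ge w\|G(\zeta)f\|^2$ and $\pi\rho(k,z)=w\|\psi\|^2$.
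\end{proof}

\subsection{Superharmonic majorants.}
Given $N$, $J$ and $\lambda\ge1$, define for all real $k$
\[
F=\lambda^{-1}Z^*\bigl(QK(\zeta)Q-i\lambda^{-1}ZZ^*-z\bigr)^{-1}Z,\qquad
\varphi_J(\zeta,z)=\min\bigl(1,\ \lambda^{-1}b_J+\operatorname{tr}\Im F\bigr).
\]
The trace is a sum of nonnegative terms and is allowed to be infinite. We write $\varphi=\varphi_J$ when $k\in J$.

By \eqref{ward}, $\Im F\ge F^*F$. The operator $F_0=\lambda^{-1}Z^*G_NZ$ satisfies $F_0=F-iFF_0$, so $\|F\|\le\frac12$ implies $\|F_0\|\le1$. Therefore
\begin{equation}\label{detect}
X_N(\zeta,z)>2\lambda\quad\Longrightarrow\quad\varphi(\zeta,z)\ge\tfrac14 .
\end{equation}
Apply part (b) of the Appendix to each term of the trace, and use the concavity of $\min(1,\cdot)$. With $*_k$ and $*_E$ denoting convolution in $k$ and in $E$, we get
\begin{gather}
(\cP_{y_1}*_k\varphi_J)(\zeta,z)\le\varphi_J(\zeta-iy_1,z),\qquad
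(\cP_{w_1}*_E\varphi_J)(\zeta,z)\le\varphi_J(\zeta,z+iw_1),\label{super}\\
\varphi_J(\zeta,z+s)\le\Bigl(1+\frac{|s|}{w+yN^2}\Bigr)^2\varphi_J(\zeta,z),\qquad s\in\R.\label{harn}
\end{gather}
If $y\ge N^{-2}$, then \eqref{ward4} and \eqref{b} give $\varphi_J\lesssim b_J/\lambda$. Since $\chi_J(k)\lesssim|J|\cP_{|J|}(k-k_J)$, it follows from \eqref{super} that, for all $y\ge0$,
\begin{equation}\label{coarse}
\int_J\varphi_J(k-iy,z)\,dk\lesssim|J|\,b_J/\lambda .
\end{equation}
Put
\[
\cA_N(y,w)=\int\varphi(k-iy,E+iw)\,d\m .
\]
If $w\ge1$, then \eqref{harn} gives $\varphi(\zeta,E+iw)\lesssim\la E\ra^2\varphi(\zeta,iw)$. Hence, by \eqref{coarse} and \eqref{b},
\begin{equation}\label{w1}
\cA_N(y,w)\lesssim1/\lambda\qquad\text{for }w\ge1 .
\end{equation}

\begin{lemma}\label{transfer}
For $y_1,w_1>0$,
\[
\int_I\int_\R\varphi(k-iy,E+iw)\,\rho(k-iy_1,E+iw_1)\,dE\,dk
\le\cA_N(y+y_1,w+w_1)+C(y_1N^2)^{1/2}.
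\]
If $y_1=N^{-2}$, then the left-hand side is at most $C_1/\lambda$ with a constant $C_1$.
\end{lemma}
\begin{proof}
We have $\rho(\cdot-iy_1,z)=\cP_{y_1}*\rho(\cdot,z)$ and $\rho(k,\cdot+iw_1)=\cP_{w_1}*\mu_k$. In particular, the integral of $\rho$ in $E$ is always one.

For each $J$, move the convolution in $k$ onto $\chi_J\varphi_J$. The part of the resulting integral over $k\in J$ is estimated by \eqref{super}, and these parts add up to at most $\cA_N(y+y_1,w+w_1)$. The remaining part is at most
\[
\int_{\R\setminus J}\cP_{y_1}*\chi_J\,dk=\int\min(|J|,|s|)\cP_{y_1}(s)\,ds\lesssim|J|(y_1/|J|)^{1/2}.
\]
This proves the first claim. If $y_1=|J|$, then Harnack's inequality gives $\rho(k-iy_1,z)\lesssim\rho(k_J-iy_1,z)$ for $k\in J$. The second claim now follows from \eqref{coarse} and \eqref{b}.
\end{proof}

\noindent{\it Proof of Theorem \ref{avg}.} By \eqref{detect}, it suffices to find $C_2$ such that
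\begin{equation}\label{A}
\cA_N(y,w)\le C_1/\lambda+C_2(T/N)^c
\end{equation}
under the assumptions of the theorem. Put $a=T/N$. Below we choose a small $a_0$ that does not depend on $C_2$, and then set $C_2=1+|I|a_0^{-c}$. Thus \eqref{A} is trivial for $a>a_0$. For $a\le a_0$ we use induction on $\lfloor\log_2T\rfloor$, for all $N,\lambda,y,w$ at once.

Choose $M$ with $M\le Na^{1/10}<2M$. Then $M\ge a^{-9/10}/2\ge N_*$. Put
\[
\eta=a^{2c},\qquad w_1=\eta^2/T,\qquad T_1=Ta^{1/6},\qquad T_2=\max(1,Ta^{2/5}).
\]
Let $y_1=1/(T_1N^2)$ if $T_1\ge\eta^{-2}$, and let $y_1=N^{-2}$ otherwise. In both cases $y_1\le M^{-2}$ and
\begin{equation}\label{y1}
y_1M^2/w_1\le a^{1/30}\eta^{-4}\le\eta^{20}.
\end{equation}
Denote by $\m_1$ the measure $\rho(k,E+iw_1)\,dE\,dk$ on $I\times\R$. By \eqref{harn}, $\varphi$ is $CT$-Lipschitz in $E$. Since $0\le\varphi\le1$ and $(Tw_1)^{1/2}=\eta$,
\begin{equation}\label{st1}
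\cA_N(y,w)\le\int\varphi(k-iy,E+iw)\,d\m_1+C\eta .
\end{equation}

Let $\Omega$ be the set of $(k,E)$ for which $|E|\le1/\eta$ and
\[
X_M(k-iy',E+i/T_2)\le2/\eta\qquad\text{for } y'\in\{0,y_1\}.
\]
The first condition fails on a set of $\m_1$-measure $O(\eta)$. By \eqref{detect} and \eqref{super}, the second one fails for a given $y'$ on a set of $\m_1$-measure at most $4\cA_M(y',1/T_2+w_1)$, taken with $\lambda=1/\eta$. If $T_2=1$, we apply \eqref{w1}. Otherwise $T_2\le T/2$ and $T_2/M\le2a^{13/10}\le a^{7/6}$, and we apply the induction hypothesis. So the complement of $\Omega$ has $\m_1$-measure $O(\eta+C_2a^{7c/6})$.

On $\Omega$ we use Lemma~\ref{compare} with $y_1$ and $w_1$. By \eqref{Xh}, $X_M(k-iy',E+iw_1)\lesssim a^{-2/5}\eta^{-3}$. Since $1/(Mw_1)\le2a^{9/10}\eta^{-2}$, we have $\theta\lesssim a^{1/2}\eta^{-5}\le\eta^{20}$. Together with \eqref{triv} and \eqref{y1}, this gives $\varkappa\lesssim\eta$. Now \eqref{st1} yields
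\[
\cA_N(y,w)\le\int_I\int_\R\varphi(k-iy,E+iw)\rho(k-iy_1,E+iw_1)\,dE\,dk+C(\eta+C_2a^{7c/6}).
\]
We estimate the integral by Lemma~\ref{transfer}. If $T_1<\eta^{-2}$, it is at most $C_1/\lambda$. Otherwise it is at most $\cA_N(y+y_1,w+w_1)+C\eta$, and the induction hypothesis applies with $T_1\in[1,T/2]$. In both cases,
\[
\cA_N(y,w)\le C_1/\lambda+C\bigl(a^{2c}+C_2a^{7c/6}\bigr),
\]
where $C$ does not depend on $C_2$. This implies \eqref{A} if $a_0$ is small. For $T<2$ the induction hypothesis was not used, so the proof is complete.\qed\medskip

Theorem~\ref{avg} says nothing when $y=0$ and $w\ll1/N$. We reach that range by one more averaging step, on a set where $\rho$ is known to vary slowly.

\begin{corollary}\label{step}
Let $\cG\subset I\times\R$ be a Borel set. Suppose that
\begin{equation}\label{slow}
\rho(k-iy,E'+iw)\ge\tfrac12\rho(k,E'+iw)\quad\text{whenever }(k,E)\in\cG,\ |E'-E|\le w .
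\end{equation}
If $L\ge1$ and $L/N\le yN^2\le1/L$, then
\[
\m\bigl(\cG\cap\{X_N(k,E+iw)>\lambda\}\bigr)\lesssim\lambda^{-1}+L^{-c}.
\]
\end{corollary}
\begin{proof}
We may assume $\lambda\ge2$, and we define $\varphi$ with $\lambda/2$ in place of $\lambda$. Let $(k,E)$ belong to the set in question. By \eqref{detect} and \eqref{harn}, $\varphi(k,E'+iw)\ge1/16$ for $|E'-E|\le w$. This interval carries half of the mass of $\cP_w(E-\cdot)$. Hence, by \eqref{slow}, the measure of the set is at most
\[
64\int_I\int_\R\varphi(k,E'+iw)\rho(k-iy,E'+iw)\,dE'dk .
\]
Apply Lemma~\ref{transfer}, and then \eqref{A} with $T=1/(yN^2)$.
\end{proof}

\section{Induction on scales and proof of the main result.}\label{s4}

Fix $0<\alpha\le1/100$ and put $\gamma=\alpha/4$, $\delta=\alpha\gamma/10$. In this section constants may depend on $\alpha$. We take a large integer $s$ and then a much larger power of two $N_{-1}$; constants do not depend on these two numbers. For $n\ge0$, define
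\[
s_n=10\lceil(1+\gamma)^ns\rceil,\qquad r_n=2^{s_n},\qquad N_n=N_{-1}r_n,\qquad
w_n=N_n^{-1}r_n^{-1/10}.
\]
For large $s$ we have
\begin{equation}\label{scales}
r_{n+1}\le r_n^2,\qquad w_n/w_{n+1}\le r_n^{\alpha/3},\qquad (r_0r_1\cdots r_n)^\delta\le r_n^{\alpha/5}.
\end{equation}
Write $z_n=E+iw_n$. Let $\cG_{-1}=I\times[0,1]$, and let $\cG_n$ consist of all $(k,E)\in\cG_{n-1}$ such that
\begin{equation}\label{good}
\max_NX_N(k,z_n)\le r_n^\delta,\qquad \prod_N\bigl(1+C_0\eps_NX_N(k,z_n)\bigr)\le r_n^\delta .
\end{equation}
Here $N$ runs over the $O(s_n)$ powers of two in $[N_{n-1},1/w_n]$.

\begin{lemma}\label{decay}
Let $n\ge0$, $(k,E)\in\cG_n$ and $|E'-E|\le w_{n+1}$. Put $z=E'+iw_{n+1}$ and $\psi=G(k,z)f$. If $s$ is large, then
\[
N^{-\sigma}[\psi]_N+\|Q_N\psi\|\lesssim(N/N_{-1})^{-\sigma+4\alpha}\|\psi\|
\qquad\text{for }N_0\le N\le N_n .
\]
\end{lemma}
\begin{proof}
We first estimate the tail above $M=N_n$. Let
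\[
\widetilde\psi=P_M\psi-k^\nu G_M(k,z_n)Q_MVP_M\psi .
\]
Apply Lemma~\ref{shell} to $\widetilde\psi$, with both spectral parameters equal to $z_n$. By \eqref{good}, we get $[\widetilde\psi]_N\le r_n^\delta[\psi]_M$ for $M\le N\le1/w_n$. Summing over the dyadic blocks and using \eqref{flux} at $N=1/w_n$, we obtain $\|Q_M\widetilde\psi\|\lesssim r_n^{2\delta}M^{-\sigma}[\psi]_M$. The spectral theorem for $Q_MK(k)Q_M$ gives $\|Q_M\psi\|\lesssim(w_n/w_{n+1})\|Q_M\widetilde\psi\|$. Thus
\begin{equation}\label{top}
\|Q_{N_n}\psi\|\lesssim r_n^{\alpha/2}N_n^{-\sigma}[\psi]_{N_n}.
\end{equation}

For $N_{-1}\le N<N_n$, define $m=m(N)$ by $N_{m-1}\le N<N_m$. We use \eqref{rec} with $z_m$ as the auxiliary spectral parameter. Since $|z-z_m|\le2w_m$,
\begin{equation}\label{rec2}
[\psi]_{2N}\le\bigl(1+C_0\eps_NX_N(k,z_m)\bigr)[\psi]_N+Cr_m^{\delta/2-1/20}N^\sigma\|Q_N\psi\| .
\end{equation}
Put
\[
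\Theta_N=\prod_{N_{-1}\le N'<N}\bigl(1+C_0\eps_{N'}X_{N'}(k,z_{m(N')})\bigr),\qquad
\Xi=\max_{N_{-1}\le N\le N_n}[\psi]_N/\Theta_N .
\]
By \eqref{scales} and \eqref{good}, $\Theta_{2N'}\le r_{m(N')}^{\alpha/5}$. For $N\le N'<N_n$, we also have $r_{m(N')}\le(r_mN'/N)^2$ and $r_n\le r_mN_n/N$. Therefore \eqref{top} gives
\begin{equation}\label{tail}
N^\sigma\|Q_N\psi\|\lesssim\Xi\Bigl(\sum_{N\le N'<N_n}(N/N')^\sigma r_{m(N')}^\alpha+(N/N_n)^\sigma r_n^\alpha\Bigr)\lesssim r_m^{2\alpha}\,\Xi .
\end{equation}
Divide \eqref{rec2} by $\Theta_{2N}$ and sum in $N$. As $\delta/2-1/20+2\alpha\le-1/40$, we get
\[
\Xi\le[\psi]_{N_{-1}}+C\,\Xi\sum_{m\ge0}s_mr_m^{-1/40}.
\]
For large $s$, this and \eqref{triv} imply $\Xi\lesssim N_{-1}^\sigma\|\psi\|$. If $N\ge N_0$, then $r_m\le(N/N_{-1})^2$. The lemma follows from \eqref{top}, \eqref{tail} and the definition of $\Xi$.
\end{proof}

\begin{lemma}\label{meas}
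If $s$ is large and $N_{-1}$ is large enough in terms of $s$, then $\m(\cG_{n-1}\setminus\cG_n)\lesssim s_n^{-1/4}$ for all $n\ge0$.
\end{lemma}
\begin{proof}
We claim that there is a set $\cG\subset\cG_{n-1}$ with $\m(\cG_{n-1}\setminus\cG)\lesssim r_n^{-\delta}$ such that
\begin{equation}\label{weak}
\m\bigl(\cG\cap\{X_N(k,z_n)>\lambda\}\bigr)\lesssim\lambda^{-1}+r_n^{-c/6},
\qquad N_{n-1}\le N\le1/w_n .
\end{equation}
To prove it, we check the assumptions of Corollary~\ref{step} with $w=w_n$. Let $z=E'+iw$, where $|E'-E|\le w$.\smallskip

{\it The case $n=0$.} Put $r=r_0$, $M=N_{-1}/r^2$ and $y=w/(rM^2)$. Take $N_{-1}\ge r^6$ so large that $M\ge N_*$ and $\eps_M\le r^{-6}$. Then $r/N\le yN^2\le1/r$ for all $N$ in \eqref{weak}.

Let $\cG$ be the part of $\cG_{-1}$ on which $X_M(k-iy',E+ir/M)\le r$ for $y'\in\{0,y\}$. By Theorem~\ref{avg} with $T=M/r$, we have removed a set of measure $O(r^{-c})$. On $\cG$, \eqref{Xh} gives $X_M(k-iy',z)\lesssim r^6$. So, in Lemma~\ref{compare}, $\theta\lesssim\eps_M^2r^{10}\le r^{-2}$, and \eqref{triv} yields $\varkappa\lesssim r^{-1/2}$. This proves \eqref{slow}.\smallskip

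{\it The case $n\ge1$.} Put $r=r_{n-1}$, $M=N_{n-1}$ and $y=wr^{1/2}/M^2$. We have $1/(Mw)\le r^{0.11}$ and $M\ge r$. Hence $y\le w$, and $r^{1/3}/N\le yN^2\le r^{-1/3}$ for all $N$ in \eqref{weak}.

Let $\cG$ be the part of $\cG_{n-1}$ on which $X_M(k-iy,z_n)\le r^\alpha$. By Theorem~\ref{avg} with $T=1/(yM^2)$, we have removed a set of measure $O(r^{-\alpha}+r^{-c/3})$. On $\cG$, both $X_M(k-iy,z)$ and $X_M(k,z)$ are $O(r^\alpha)$, by \eqref{Xh}, \eqref{scales}, and \eqref{good} at the step $n-1$. So $\theta\lesssim r^{0.12}$. Now Lemma~\ref{decay} gives
\[
\varkappa\lesssim r^{1/4-\sigma+4\alpha}\le r^{-1/25}.
\]
This proves \eqref{slow}, and the claim follows.\smallskip

By \eqref{weak}, the first condition in \eqref{good} fails on a subset of $\cG$ of measure $O(s_nr_n^{-\delta})$; here we use $\delta<c/6$. For the same reason,
\[
\int_\cG\min\bigl(X_N(k,z_n),r_n^\delta\bigr)^{1/2}d\m\lesssim1 .
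\]
Since $\log(1+h)\le\sqrt h$ for $h\ge0$, Chebyshev's inequality shows that the subset of $\cG$ on which only the second condition fails has measure at most
\[
\frac{C}{s_n}\sum_{N_{n-1}\le N\le1/w_n}\eps_N^{1/2}
\lesssim s_n^{-1/4}\Bigl(\sum_N\eps_N^2\Bigr)^{1/4}.\qedhere
\]
\end{proof}

\noindent{\it Proof of Theorem \ref{main}.} By Lemma~\ref{meas}, the complement of $\bigcap_n\cG_n$ in $I\times[0,1]$ has $\m$-measure $O(s^{-1/4})$. Let $s\to\infty$. We see that for a.e.\ $k\in I$ and $\mu_k$-a.e.\ $E\in[0,1]$, the point $(k,E)$ belongs to $\bigcap_n\cG_n$ for some choice of $s$ and $N_{-1}$.

For such a point, put $\psi_n=G(k,E+iw_n)f$ and $\phi_n=\psi_n/\|\psi_n\|$. By Lemma~\ref{decay},
\begin{equation}\label{tight}
\limsup_{n\to\infty}\|Q_N\phi_n\|\le C_{k,E}N^{-\sigma+4\alpha}\qquad\text{for all }N\ge N_0 .
\end{equation}
By \eqref{triv}, the norms $\|\Lambda_k\phi_n\|$ are bounded. Each operator $P_N\Lambda_k^{-1}$ is compact. Hence the sequence $\{\phi_n\}$ is precompact in $\cH$.

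For $\mu_k$-a.e.\ $E$, we have $\liminf_{w\to0}w^{-1}\mu_k([E-w,E+w])>0$, and therefore $\|\psi_n\|\to\infty$. Then
\[
(K(k)-E)\phi_n=f/\|\psi_n\|+iw_n\phi_n\to0 ,
\]
so $E$ is an eigenvalue. There are only countably many eigenvalues, so $\mu_k$ is pure point on $[0,1]$.

If $E\in[0,1]$ is an atom of $\mu_k$, then $\phi_n$ converges to a nonzero multiple of $\Pi_Ef$, where $\Pi_E$ is the eigenprojection. By \eqref{tight}, $\Pi_Ef\in L^2_tH^{\sigma'}_x$ for all $\sigma'<\sigma-4\alpha$.

Apply this to all $I$, to all basis vectors $f$, and to sequences $\sigma\to\frac12$, $\alpha\to0$. For a.e.\ $k>0$, the spectral subspace of $K(k)$ for $[0,1)$ is then spanned by the vectors $\Pi_Ef$. They have the required regularity, and it is preserved by the Gram--Schmidt process. Multiplication by $e^{it}$ shifts the spectrum by one, so the same holds on every interval $[p,p+1)$, $p\in\Z$.\qed

\section{Exceptional values of the parameter.}\label{s5}

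Here we show that every irrational $k$ is exceptional for some potential. The argument is a Baire category argument of the type used in \cite{S}. Since $k$ is fixed, we may take $\nu=0$. Let $\mathcal C$ be the Banach space of real continuous functions on $\T^2$ whose mean in $x$ vanishes for every $t$.

\begin{theorem}
Let $k>0$ be irrational. Then $K(k)$ has no eigenvalues for a residual set of $V\in\mathcal C$.
\end{theorem}
\begin{proof}
Fix a basis vector $f$, and let $\mu_V$ be its spectral measure for $K=K(k)$. The functional
\[
\Sigma(\mu)=\sum_E\mu(\{E\})^2=\inf_{T>0}\iint e^{-T|E-E'|}d\mu(E)\,d\mu(E')
\]
is upper semicontinuous under weak convergence of probability measures. So $V\mapsto\Sigma(\mu_V)$ is upper semicontinuous, and its points of continuity form a residual set. It suffices to show that $\mu_V$ has no atoms at such points.

Suppose that $\mu_V(\{E\})=a>0$, and put $\phi=a^{-1/2}\Pi_Ef$. Choose a trigonometric polynomial $g$ such that $\phi'=\Pi_Eg/\|\Pi_Eg\|$ satisfies $\|\phi-\phi'\|^2\le\frac12$. By Weyl's equidistribution theorem, there are $e_j=e^{i(p_jt+n_jx)}$ with $n_j\to\infty$ and $p_j+kn_j^2\to E$. For large $j$, the potential $V_j=V+\epsilon(e_j\bar g+\bar e_jg)$ belongs to $\mathcal C$. Let $K_j$ be its Floquet operator.\smallskip

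(A) {\it The limit $j\to\infty$.} Denote the mean in $x$ by $\la\cdot\ra_x$. On $\cH\oplus L^2(\T_t)$, consider the self-adjoint operator
\[
\mathbf K_\epsilon(u,h)=(Ku,\,-ih'+Eh)+\epsilon\mathbf B(u,h),\qquad
\mathbf B(u,h)=(gh,\la\bar gu\ra_x).
\]
Put $\iota_j(u,h)=u+e_jh$. If $u$ and $h$ are trigonometric polynomials, then
\[
(K_j\iota_j-\iota_j\mathbf K_\epsilon)(u,h)
=e_j\bigl(Vh+\epsilon\bar gu-\epsilon\la\bar gu\ra_x\bigr)+\epsilon\bar e_jgu+\epsilon e_j^2\bar gh+o(1).
\]
The function in parentheses has zero mean in $x$. Hence the right-hand side tends to zero after multiplication by $\Lambda_k^{-1}$, by dominated convergence in the Fourier expansion. For nonreal $z$, the operators $(K_j-z)^{-1}\Lambda_k$ are uniformly bounded, and the trigonometric polynomials form a core for $\mathbf K_\epsilon$. Therefore
\[
(K_j-z)^{-1}f-\iota_j(\mathbf K_\epsilon-z)^{-1}(f,0)\to0 .
\]
It follows that $\mu_{V_j}$ converges weakly to the spectral measure $\mu^\epsilon$ of $(f,0)$ for $\mathbf K_\epsilon$.\smallskip

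(B) {\it The limit $\epsilon\to0$.} Clearly, $\mu^\epsilon\to\mu_V$ weakly. Let $v_\epsilon$ be unit eigenvectors of $\mathbf K_\epsilon$ with eigenvalues $E_\epsilon\to E$, and suppose that $v_\epsilon$ converges weakly to $v\ne0$ along a sequence. Then $v$ belongs to $\mathcal N=\ker(K-E)\oplus\mathbb C$. For $v'\in\mathcal N$,
\[
(E_\epsilon-E)\la v_\epsilon,v'\ra=\epsilon\la v_\epsilon,\mathbf Bv'\ra .
\]
So $v$ is an eigenvector of the compression of $\mathbf B$ to $\mathcal N$. Thus either $v$ is a multiple of $(\phi',\pm1)$, or $v=(u,0)$ with $u\perp\phi'$. In both cases $|\la(f,0),v\ra|^2\le a/2$.

Hence the atoms of $\mu^\epsilon$ that approach $E$ have mass at most $a/2+o(1)$ each, while their total mass is at most $a+o(1)$. Using upper semicontinuity away from $E$, we get
\[
\limsup_{\epsilon\to0}\limsup_{j\to\infty}\Sigma(\mu_{V_j})
\le\limsup_{\epsilon\to0}\Sigma(\mu^\epsilon)\le\Sigma(\mu_V)-a^2/2 .
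\]
Since $\|V_j-V\|_\infty\le2\epsilon\|g\|_\infty$, the potential $V$ is not a point of continuity.
\end{proof}

\section{Appendix.}

\noindent{\it Standard facts about dissipative resolvents.} Let $H(\zeta)$ be either $K(\zeta)$ or $Q_NK(\zeta)Q_N$, where $k$ is now any real number. Let $O\ge0$ be a bounded operator and put $G=(H(\zeta)-iO-z)^{-1}$. The inner product is linear in the first argument.\smallskip

{\it (a) Energy identity.} The operator $H(\zeta)-iO$ is a bounded perturbation of a diagonal operator, and both have nonpositive imaginary parts. So $G$ exists for $w>0$, and
\begin{equation}\label{ward}
\Im\la Gg,g\ra=w\|Gg\|^2+y\la WGg,Gg\ra+\la OGg,Gg\ra .
\end{equation}
The same identity holds with $G^*$ in place of $G$ on the right-hand side. Since $W\ge D^2$, we obtain, for every bounded operator $Z$,
\begin{gather}
w\|GZ\|^2\le\|\Im Z^*GZ\|,\qquad w\|Z^*G\|^2\le\|\Im Z^*GZ\|,\label{ward2}\\
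\|G\|\le1/w,\qquad \|GD\|\le(yw)^{-1/2}.\label{ward3}
\end{gather}
On $Q_N\cH$ we have $y\|DGg\|^2\le|\la Gg,g\ra|\le\|DGg\|\,\|D^{-1}g\|$, so
\begin{equation}\label{ward4}
|\la Gg,g\ra|\le y^{-1}\|D^{-1}g\|^2 .
\end{equation}

{\it (b) Harmonicity.} For fixed $z$ with $w>0$, the function $\Im\la Gg,g\ra$ is nonnegative, bounded and harmonic in $\zeta$ in the lower half-plane. It is continuous up to the real line, because the trigonometric polynomials form a common core. Hence it is the Poisson integral of its boundary values. For fixed $\zeta$, it is nonnegative and harmonic in $z$ for $w>0$. On $Q_N\cH$ this remains true for $w>-yN^2$, since there $W\ge N^2$. Harnack's inequality in that half-plane gives \eqref{harn}.\smallskip

{\it (c) An operator Harnack inequality.} Let $F=Z^*G(z)Z$ and $F'=Z^*G(z')Z$. The resolvent identity and \eqref{ward2} give
\[
\|F'\|\le\|F\|+|z-z'|\Bigl(\frac{\|F\|\,\|F'\|}{\Im z\,\Im z'}\Bigr)^{1/2}.
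\]
By the inequality between the arithmetic and geometric means,
\begin{equation}\label{opharnack}
\|F'\|\le\Bigl(2+\frac{|z-z'|^2}{\Im z\,\Im z'}\Bigr)\|F\| .
\end{equation}

\end{document}
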